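\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\newcommand{\w}{\omega}
\newcommand{\sub}{\subseteq}
\newcommand{\Q}{\mathcal Q}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\pwmf}{\mathcal P(\omega)/\mathrm{Fin}}
\newcommand{\dd}{\mathfrak d}
\newcommand{\bb}{\mathfrak b}
\newcommand{\ch}{\mathsf{CH}}
\newcommand{\oca}{\mathsf{OCA}}
\newcommand{\ogr}{\mathsf{OGR}}
\newcommand{\forces}{\Vdash}
\newcommand{\rest}{\!\restriction\!}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

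\title[Bowties of unitaries]{Bowties of unitaries and \\ automorphisms of the Calkin algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brian and Dow build nontrivial automorphisms of $\pwmf$ from coherent $\omega_1$-sequences called bowties. We define an analogous notion for the Calkin algebra, and prove that a bowtie of unitaries exists if and only if $\mathfrak d=\aleph_1$. In particular, $\mathfrak d=\aleph_1$ by itself implies that the Calkin algebra has an outer automorphism. This removes the hypothesis $2^{\aleph_0}<2^{\aleph_1}$ from a theorem of Farah and Geschke, and it applies to the Sacks, Silver, and random models.

We then show that every automorphism of the Calkin algebra is inner in the Laver model and in the Mathias model, although $\pwmf$ has nontrivial automorphisms in both. This follows from a strengthening of Farah's rigidity theorem, in which the Open Coloring Axiom is replaced by a strictly weaker reflection principle for open graphs.
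\end{abstract}

\maketitle

%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%

The \emph{Calkin algebra} $\Q$ is the algebra of bounded operators on $\ell_2$ modulo the compact operators. An automorphism of $\Q$ is \emph{inner} if it has the form $\Ad u: a\mapsto uau^*$ for a unitary $u\in\Q$, and \emph{outer} otherwise. Brown, Douglas, and Fillmore asked in \cite{BDF} whether outer automorphisms exist. Phillips and Weaver proved in \cite{PW} that they do under $\ch$, and Farah proved in \cite{Farah} that they do not under $\oca$, Todor\v{c}evi\'c's Open Coloring Axiom from \cite{Todorcevic}.

Much less is known between these two extremes. Farah's own construction of an outer automorphism uses $\ch$ twice: once to obtain $\dd=\aleph_1$, and once to avoid the inner automorphisms. Geschke observed that the second use can be replaced by a counting argument if $2^{\aleph_0}<2^{\aleph_1}$ (see \cite[Section 1]{Farah}). This pair of assumptions is still the one used in the recent survey \cite{FGVV}, and it fails in the usual forcing extensions of a model of $\mathsf{GCH}$ with $\mathfrak c=\aleph_2$. Farah and Shelah used it in \cite{FS} to obtain, from a measurable cardinal, a model where $\Q$ has outer automorphisms and all automorphisms of $\pwmf$ are trivial.

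For $\pwmf$ the picture is fuller. Shelah and Stepr\={a}ns proved in \cite{SS} that there are nontrivial automorphisms in the Laver, Mathias, Miller, Sacks, and Silver models. Brian and Dow \cite{BD} recently found a simple source for them. A \emph{bowtie} is a coherent $\w_1$-sequence of partial permutations whose later increments leave any given set invariant. Such a sequence converges to an automorphism, which is nontrivial because of its structure and not because of any count. The comparison leaves three problems about $\Q$:
\begin{itemize}
\item[$\circ$] Is $\dd=\aleph_1$ alone enough to give an outer automorphism?
\item[$\circ$] Does $\Q$ have outer automorphisms in the classical models with $\bb=\aleph_2$, such as those of Laver and Mathias?
\item[$\circ$] Can the Farah--Shelah separation be reversed, so that $\Q$ is rigid and $\pwmf$ is not?
\end{itemize}
The answers are yes, no, and yes. Our main results are the following.
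\begin{itemize}
\item[$\circ$] There is a bowtie of unitaries in $\Q$ if and only if $\dd=\aleph_1$ (Theorem~\ref{thm:bowtie}). Thus $\dd=\aleph_1$ implies that $\Q$ has an outer automorphism. The supply of bowties in $\Q$ is governed by $\dd$, and the Laver property, which provides them in \cite{BD}, is not enough.
\item[$\circ$] Every automorphism of $\Q$ is inner provided that uncountable chromatic number of open graphs reflects to subspaces of size $<\bb$ (Theorem~\ref{thm:inner}). This principle, denoted $\ogr$, is strictly weaker than $\oca$.
\item[$\circ$] $\ogr$ holds in the Laver and Mathias models (Theorem~\ref{thm:models}).
\end{itemize}
Of the five models considered in \cite{BD}, this decides all but the Miller model. There we show only that no bowtie of unitaries exists.

We take the term bowtie from \cite{BD}. As in \cite[Section 4]{BD}, we reflect a counterexample to an intermediate model and show that it cannot survive the rest of the iteration. The slowly varying diagonal unitaries of Section~2, and the division of the rigidity proof into a local and a global step, are due to Farah \cite{Farah}; see also \cite{CF}. We replace counting by the recursion used to build a Hausdorff gap, much as Dow, Simon, and Vaughan \cite{DSV} did for derived limits. Open graphs indexed by the branches of a tree go back to Veli\v{c}kovi\'c \cite{Velickovic}, and infinite amplification is a standard device in the theory of extensions. What makes $\oca$ unnecessary is Lemma~\ref{lem:small}, which says that in $\mathsf{ZFC}$ an automorphism has a completely positive lifting on any set of fewer than $\bb$ block-diagonal operators.

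%%%%%%%%%%%%
\section{Bowties of unitaries}
%%%%%%%%%%%%

In this section we determine when $\Q$ admits a bowtie. Let $H=\ell_2(\w)$ and let $\pi:\B(H)\to\Q$ be the quotient map. We write $S\approx T$ when $S-T$ is compact, and $\|T\|_e$ for $\|\pi(T)\|$. A sequence $z\in\TT^\w$ is identified with the corresponding diagonal unitary. For the cardinals $\bb$ and $\dd$, see \cite{Blass}.

We use the following case of the Johnson--Parrott theorem \cite{JP}. If a von Neumann algebra $M\sub\B(H)$ is isomorphic to a product of matrix algebras, then every operator commuting with $M$ modulo the compact operators is a compact perturbation of a member of the commutant $M'$. In particular, a unitary of $\Q$ that commutes with the image of every diagonal operator is $\pi(z)$ for some $z\in\TT^\w$.

A \emph{partition} is an infinite set $E\sub\w$ containing $0$. Its \emph{blocks} $E_0,E_1,\dots$ are the intervals running from one point of $E$ up to, but not including, the next. Two integers are \emph{$E$-close} if they lie in the same block or in adjacent blocks. Let $f_E(i)$ be the largest integer that is $E$-close to $i$, and write $E\leq^*F$ when $f_E\leq^*f_F$. Equivalently, all but finitely many $E$-close pairs are $F$-close. This holds if $F\sub^*E$, and it also holds whenever $F$ is sufficiently sparse. The functions $f_E$ are cofinal in $\w^\w$, so this order has bounding number $\bb$ and cofinality $\dd$.

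Let $\D[E]=\prod_n\B(\ell_2(E_n))$ be the algebra of block-diagonal operators. Let $\D^0[E]$ and $\D^1[E]$ be the corresponding algebras for the coarser partitions with blocks $E_{2n}\cup E_{2n+1}$ and $E_{2n-1}\cup E_{2n}$, respectively (where $E_{-1}=\emptyset$). Then $\T[E]=\D^0[E]+\D^1[E]$ consists of the operators whose $(i,j)$ entry vanishes unless $i$ and $j$ are $E$-close. For $z\in\TT^\w$, put
$$\osc_E(z)\,=\,\limsup_n\,\diam z[E_n\cup E_{n+1}].$$

\begin{lemma}\label{lem:basic}
Let $E$ and $F$ be partitions, and let $z\in\TT^\w$.
\begin{enumerate}
\item $\Q$ is the union of the sets $\pi(\T[E])$, and if $E\leq^*F$ then $\pi(\T[E])\sub\pi(\T[F])$.
\item $\pi(z)$ commutes with $\pi(\D[E])$ if and only if $\diam z[E_n]\to0$. Hence $\pi(z)$ commutes with $\pi(\T[E])$ if and only if $\osc_E(z)=0$.
\item If $T\in\T[E]$, then $\|zT-Tz\|_e\leq6\osc_E(z)\|T\|_e$.
\end{enumerate}
\end{lemma}
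\begin{proof}
The first half of $(1)$ and all of $(2)$ are proved in \cite[Section 1]{Farah}, and the second half of $(1)$ is immediate. For $(3)$, let $T_0\in\D^0[E]$ be the block-diagonal part of $T$, and let $T_1=T-T_0\in\D^1[E]$. Then $\|T_0\|_e\leq\|T\|_e$ and $\|T_1\|_e\leq2\|T\|_e$. In the seminorm $\|\cdot\|_e$, the unitary $z$ is within $\osc_E(z)$ of the center of $\D^0[E]$, and likewise for $\D^1[E]$. So $\|zT_i-T_iz\|_e\leq2\osc_E(z)\|T_i\|_e$ for $i=0,1$.
\end{proof}

Suppose $\langle u_\alpha:\alpha<\w_1\rangle$ is a sequence of unitaries in $\Q$ such that
\begin{itemize}
\item[$\circ$] for every $a\in\Q$, the sequences $u_\alpha au_\alpha^*$ and $u_\alpha^*au_\alpha$ are both eventually constant.
\end{itemize}
The eventual values define two mutually inverse $*$-homomorphisms, so $\Phi(a)=\lim_\alpha u_\alpha au_\alpha^*$ is an automorphism of $\Q$. We call the sequence a \emph{bowtie of unitaries} if $\Phi$ is outer. As in \cite{BD}, any given element is fixed by all sufficiently late increments $u_\alpha^*u_\beta$.

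\begin{theorem}\label{thm:bowtie}
There is a bowtie of unitaries if and only if $\dd=\aleph_1$. In particular, if $\dd=\aleph_1$ then $\Q$ has an outer automorphism.
\end{theorem}
\begin{proof}
Suppose first that $\dd=\aleph_1$, and fix a cofinal family $\{F^\alpha:\alpha<\w_1\}$ of partitions. Our unitaries will be diagonal, and we specify the increments of their arguments. For $x\in\mathbb R^\w$ and a finite interval $I$, write $x(I)=\sum_{i\in I}x(i)$. Call $x$ \emph{$E$-small} if
$$\max\{|x(I)|:I\text{ is a subinterval of }E_n\}\to0\quad\text{as }n\to\infty.$$
We construct partitions $E^\alpha$ and sequences $x_\alpha\in\mathbb R^\w$ for $\alpha<\w_1$. Say that $\alpha$ is \emph{$k$-separated} from a pair $(E,x)$ if there is an interval $I\sub[k,\infty)$, contained in a block of $E$ and in a block of $E^\alpha$, such that $(x-x_\alpha)(I)>k$. For each $\beta<\w_1$ we arrange that $F^\beta\leq^*E^{\beta+1}$, and that:
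\begin{itemize}
\item[(i)] if $\alpha<\beta$ then $E^\beta\sub^*E^\alpha$, and the number of blocks of $E^\alpha$ inside $E^\beta_n$ tends to infinity with $n$;
\item[(ii)] if $\alpha<\beta$ then $x_\beta-x_\alpha$ is $E^\alpha$-small;
\item[(iii)] for every $k$, all but finitely many $\alpha<\beta$ are $k$-separated from $(E^\beta,x_\beta)$.
\end{itemize}
By (i), an $E^\beta$-small sequence is $E^\alpha$-small for all $\alpha<\beta$. We also need the following consequence of (iii) at $\gamma$.
\begin{itemize}
\item[$(*)$] If $E\sub^*E^\gamma$ and $x-x_\gamma$ is $E^\gamma$-small, then for every $k$, all but finitely many $\alpha<\gamma$ are $k$-separated from $(E,x)$.
\end{itemize}
To see this, choose $k'>k$ so large that every interval $I\sub[k',\infty)$ inside a block of $E^\gamma$ lies inside a block of $E$ and has $|(x-x_\gamma)(I)|\leq1$. Any $\alpha$ that is $k'$-separated from $(E^\gamma,x_\gamma)$ is then $k$-separated from $(E,x)$.

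Begin with $E^0=\w$ and $x_0=0$. At a successor stage, let $x_{\gamma+1}=x_\gamma$ and let $E^{\gamma+1}$ be a sufficiently sparse subset of $E^\gamma$. Then (iii) follows from $(*)$.

Now let $\beta$ be a limit ordinal. Fix $0=\gamma_0<\gamma_1<\cdots$ with supremum $\beta$, and let $E^\beta$ be a pseudo-intersection of the earlier partitions that satisfies (i). Choose integers $0=t_0<t_1<\cdots$ with $t_n\in E^{\gamma_n}$ such that, whenever $m<n$,
\begin{itemize}
\item[$\circ$] $E^{\gamma_n}\setminus t_n\sub E^{\gamma_m}$, and
\item[$\circ$] $|(x_{\gamma_n}-x_{\gamma_m})(I)|\leq2^{-n}$ for every interval $I\sub[t_n,\infty)$ inside a block of $E^{\gamma_m}$.
\end{itemize}
Let $w$ agree with $x_{\gamma_n}$ on $[t_n,t_{n+1})$. Each block of $E^{\gamma_m}$ beyond $t_{m+1}$ lies in just one of these intervals, so $w-x_{\gamma_m}$ is $E^{\gamma_m}$-small. It follows that $w-x_\alpha$ is $E^\alpha$-small for every $\alpha<\beta$.

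Let $B$ consist of the ordinals $\gamma_n$, together with those $\alpha\in[\gamma_n,\gamma_{n+1})$ that are not $n$-separated from $(E^\beta,w)$, for all $n$. By $(*)$, the set $B$ has order type $\w$. Enumerate it as $\alpha_0<\alpha_1<\cdots$. For $n\geq1$, choose pairwise disjoint intervals $I_n\sub[n,\infty)$ such that
\begin{itemize}
\item[$\circ$] $I_n$ is a block of $E^{\alpha_n}$ and lies inside a block of $E^\beta$,
\item[$\circ$] $|(w-x_{\alpha_n})(I_n)|\leq1$, and
\item[$\circ$] $I_n$ is a union of at least $(n+2)2^n$ blocks of $E^{\alpha_{n-1}}$, each of which is a union of blocks of $E^{\alpha_m}$ for every $m<n$.
\end{itemize}
Every sufficiently late block of $E^{\alpha_n}$ has these properties. Let $y$ take the value $2^{-n}$ at the first point of each of these blocks of $E^{\alpha_{n-1}}$ in $I_n$, and the value $0$ everywhere else. Set $x_\beta=w+y$.

If $n>m$, a block of $E^{\alpha_m}$ that meets $I_n$ is contained in $I_n$ and has $y$-sum at most $2^{-n}$. So $y$ is $E^{\alpha_m}$-small for every $m$, and (ii) holds. For (iii), observe that $(x_\beta-x_{\alpha_n})(I_n)\geq n+1$, so $\alpha_n$ is $n$-separated from $(E^\beta,x_\beta)$. Also, because $y\geq0$, every ordinal $k$-separated from $(E^\beta,w)$ is $k$-separated from $(E^\beta,x_\beta)$. Hence an ordinal that is not $k$-separated from $(E^\beta,x_\beta)$ is either some $\alpha_n$ with $n\leq k$, or one of the finitely many exceptions below $\gamma_k$ allowed by $(*)$. This finishes the recursion.

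Define $z_\alpha(j)=\exp\big(\mathrm i\,x_\alpha([0,j))\big)$. By (ii), $\osc_{E^\alpha}(\bar z_\alpha z_\beta)=0$ whenever $\alpha<\beta$. By Lemma~\ref{lem:basic}, the unitaries $\pi(z_\alpha)$ converge to an automorphism $\Phi$ that agrees with $\Ad\pi(z_\alpha)$ on $\pi(\T[E^\alpha])$.

Suppose $\Phi$ is inner. It fixes the image of every diagonal operator, so $\Phi=\Ad\pi(z)$ for some $z\in\TT^\w$. Then $\osc_{E^\alpha}(\bar zz_\alpha)=0$ for all $\alpha$. Moreover $x_\alpha(i)\to0$, since $x_\alpha-x_0$ is $E^0$-small. So there are a $k\geq4$ and an uncountable $A\sub\w_1$ such that, for all $\alpha\in A$, we have $|x_\alpha(i)|\leq\frac14$ for $i\geq k$, and $\bar zz_\alpha$ varies by at most $\frac14$ on $E^\alpha_n\cup E^\alpha_{n+1}$ whenever $E^\alpha_n$ meets $[k,\infty)$.

Pick $\beta\in A$ with $A\cap\beta$ infinite. By (iii), some $\alpha\in A\cap\beta$ is $k$-separated from $(E^\beta,x_\beta)$, say by the interval $[i,j)$. By the choice of $A$, the function $\bar z_\alpha z_\beta$ varies by at most $\frac12$ on $[i,j]$. But the sums $(x_\beta-x_\alpha)([i,l))$, for $i\leq l\leq j$, move from $0$ to a value above $4$ in steps of size at most $\frac12$. One of them lies in $[3,\frac72]$, so $\bar z_\alpha z_\beta$ varies by more than $1$ on $[i,j]$. This contradiction shows that $\Phi$ is outer.

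For the converse, suppose $\dd>\aleph_1$ and $\langle u_\alpha:\alpha<\w_1\rangle$ is a bowtie. Since its limit is outer, for each $\alpha$ there is a $\beta>\alpha$ such that $u_\alpha^*u_\beta$ is not a scalar. Let $v_\alpha$ be a lift of this element. Any countable set of operators commutes, modulo the compact operators, with all but countably many $v_\alpha$. We will find a countable set for which this happens with no $v_\alpha$.

Let $\rho(v,I)$ be the distance from the compression of $v$ to $\ell_2(I)$ to the scalars. For each $m$, consider the copy of $M_{2^m}(\mathbb C)$ that acts in the same way on every dyadic interval $[j2^m,(j+1)2^m)$. Put the matrix units of all these algebras into our set. We need only deal with those $v_\alpha$ that commute with all of them modulo the compact operators. For such an $\alpha$ there is a $\psi_\alpha\in\w^\w$ such that $\rho(v_\alpha,J)<2^{-m}$ for every dyadic interval $J$ of length $2^m$ with $\min J\geq\psi_\alpha(m)$.

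Choose $\varepsilon_\alpha>0$ less than the distance from $\pi(v_\alpha)$ to the scalars. For every $i$, we have $\rho(v_\alpha,[i,j))>\varepsilon_\alpha$ for all large $j$. Since $\dd>\aleph_1$, there is a single partition $E$ such that each set $Z_\alpha=\{n:\rho(v_\alpha,E_n)>\varepsilon_\alpha\}$ is infinite. Choose $m(n)\geq n$ with $2^{m(n)}\geq|E_n|$. Using $\dd>\aleph_1$ again, choose $g\in\w^\w$ such that, for each $\alpha$ under consideration, $g(n)\geq\psi_\alpha(m(n))$ for infinitely many $n\in Z_\alpha$.

Take pairwise disjoint dyadic intervals $J_n$ of length $2^{m(n)}$ with $\min J_n\geq g(n)$, and let $S$ be an isometry mapping each $\ell_2(E_n)$ into $\ell_2(J_n)$. If $v_\alpha S\approx Sv_\alpha$, then $v_\alpha\approx S^*v_\alpha S$, and so $\rho(v_\alpha,E_n)\leq\rho(v_\alpha,J_n)+o(1)$. This is impossible by the choice of $g$. Adding $S$ to our set completes the proof.
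\end{proof}

\begin{corollary}
The Calkin algebra has an outer automorphism in the Sacks, Silver, and random models. There is no bowtie of unitaries in the Laver, Mathias, or Miller model.
\end{corollary}

%%%%%%%%%%%%
\section{$\ogr$}
%%%%%%%%%%%%

An \emph{open graph} on a separable metrizable space $X$ is a symmetric, irreflexive, open subset of $X^2$. It is \emph{countably chromatic} if $X$ is a countable union of independent sets. \emph{Open graph reflection} is the following statement.

\smallskip
\begin{itemize}
\item[$\ogr$:] If an open graph on a separable metrizable space is countably chromatic on every subspace of size $<\bb$, then it is countably chromatic.
\end{itemize}
\smallskip

\noindent $\oca$ says that an open graph that is not countably chromatic has an uncountable clique, and it implies $\bb>\aleph_1$ (see \cite{Todorcevic}). So $\oca$ implies $\ogr$. The complete graph on $\mathbb R$ shows that $\ogr$ implies $\bb>\aleph_1$.

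\begin{theorem}\label{thm:inner}
$\ogr$ implies that every automorphism of $\Q$ is inner.
\end{theorem}

We begin with three lemmas of $\mathsf{ZFC}$. In all three, $H=\bigoplus_nH_n$ is a decomposition into nonzero finite-dimensional spaces, $\D=\prod_n\B(H_n)$, and $\Phi$ is an automorphism of $\Q$. An \emph{amplification} of $\D$ is a $*$-homomorphism $\sigma:\D\to\B(H)$ that is unitarily equivalent to $a\mapsto\bigoplus_n(a_n\otimes1_{\ell_2})$, or to the direct sum of this with a zero representation.

\begin{lemma}\label{lem:W}
If $\sigma$ is an amplification of $\D$, then there are isometries $W_{n,j}:H_n\to H$, for $n,j\in\w$, with pairwise orthogonal ranges, such that
$$\lim_{j\to\infty}\|hW_{n,j}-W_{n,j}a_n\|=0$$
for every $n$, every $a\in\D$, and every lift $h$ of $\Phi(\pi\sigma(a))$.
\end{lemma}
\begin{proof}
Fix $n$ and an orthonormal basis of $H_n$, with matrix units $e_{rs}$. Let $f_{rs}$ be a lift of $\Phi(\pi\sigma(e_{rs}))$, chosen so that $f_{11}$ is a projection. This projection has infinite rank, so its range contains an orthonormal sequence $\langle\eta_j:j\in\w\rangle$. Let $V_j:H_n\to H$ send the $r^{\mathrm{th}}$ basis vector to $f_{r1}\eta_j$. We have
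$$f_{r1}^*f_{s1}\approx\delta_{rs}f_{11}\qquad\text{and}\qquad hf_{s1}\approx\textstyle\sum_ra_n(r,s)f_{r1}.$$
Compact operators send the weakly null sequence $\eta_j$ to a norm null sequence. Hence $V_j^*V_j\to1$ and $\|hV_j-V_ja_n\|\to0$, while $V_j\to0$ weakly.

Now go through the pairs $(n,j)$ in order type $\w$. At each step, take one of the maps $V_{j'}$ constructed for $n$, with $j'\geq j$ so large that it is nearly isometric and nearly orthogonal to the ranges already chosen. A perturbation of norm at most $2^{-j}$ turns it into the required $W_{n,j}$.
\end{proof}

Given such isometries and $\varphi\in\w^\w$, let $W_\varphi$ be the isometry of $H$ that equals $W_{n,\varphi(n)}$ on $H_n$. For $a\in\D$ and $h\in\B(H)$, say that $\psi\in\w^\w$ is a \emph{threshold} for $(a,h)$ if
$$\|hW_{n,j}-W_{n,j}a_n\|\leq2^{-n}\quad\text{whenever }j\geq\psi(n).$$
A threshold exists whenever $h$ lifts $\Phi(\pi\sigma(a))$. If $\psi$ is a threshold for $(a,h)$ and $\psi\leq^*\varphi$, then $hW_\varphi-W_\varphi a$ is a norm convergent sum of finite rank operators. So in this case $hW_\varphi\approx W_\varphi a$.

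\begin{lemma}\label{lem:small}
If $\sigma$ is an amplification of $\D$ and $\mathcal A\sub\D$ has size $<\bb$, then there is an isometry $v\in\B(H)$ such that
\begin{equation}\label{eq:v}
\pi(\sigma(a))\,\pi(v)\,=\,\pi(v)\,\Phi(\pi(a))
\end{equation}
for all $a\in\mathcal A$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:W} to $\Phi^{-1}$. For each $a\in\mathcal A$, choose a lift $h$ of $\Phi^{-1}(\pi\sigma(a))$ and a threshold for $(a,h)$. If $\varphi$ dominates all these thresholds, then
$$\Phi^{-1}(\pi\sigma(a))\,\pi(W_\varphi)=\pi(W_\varphi)\,\pi(a)\quad\text{for all }a\in\mathcal A.$$
Applying $\Phi$ gives \eqref{eq:v} for any lift $v$ of $\Phi(\pi(W_\varphi))$. This element is an isometry of $\Q$ but not a unitary. So it lifts to a partial isometry with finite-dimensional kernel and infinite-dimensional cokernel, and hence to an isometry.
\end{proof}

Say that $\Phi$ is \emph{inner on $\D$} if it agrees with an inner automorphism on $\pi(\D)$.

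\begin{lemma}\label{lem:all}
Suppose $\sigma$ is an amplification of $\D$, that $v^*v\approx1$, and that \eqref{eq:v} holds for all $a\in\D$. Then $\Phi$ is inner on $\D$.
\end{lemma}
\begin{proof}
By \eqref{eq:v} and its adjoint, $\pi(vv^*)$ commutes with $\pi\sigma(\D)$ and lies below $\pi\sigma(1)$. By the Johnson--Parrott theorem and functional calculus, $vv^*\approx e$ for a projection $e\leq\sigma(1)$ commuting with $\sigma(\D)$. Write $e=\bigoplus_n(1_{H_n}\otimes e_n)$. Applying \eqref{eq:v} to the finite rank operator $1_{H_n}$ shows that $e_n$ has finite rank $r_n$.

Conjugation by $\pi(v)$ is an isomorphism from $\Q$ onto $\pi(e)\Q\pi(e)$, and it sends $\Phi(\pi(a))$ to $\pi(\sigma(a)e)$. Since $\Phi$ is injective, $r_n\geq1$ for all but finitely many $n$. If $r_n\geq2$ for infinitely many $n$, then the commutant of $\pi(\sigma(\D)e)$ in $\pi(e)\Q\pi(e)$ is not commutative. This is impossible, because by the Johnson--Parrott theorem the commutant of $\pi(\D)$ in $\Q$ is its center. So $r_n=1$ for all but finitely many $n$.

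Therefore there is a partial isometry $y$ with $y^*y\approx1$, with $yy^*\approx e$, and with $\sigma(a)y=ya$ for all $a\in\D$. Then $u=\pi(v^*y)$ is a unitary, and $\Phi(\pi(a))u=\pi(v^*\sigma(a)y)=u\pi(a)$ for all $a\in\D$.
\end{proof}

The next proposition is the main step. It uses $\ogr$ to pass from fewer than $\bb$ operators to all of them.

\begin{proposition}\label{prop:local}
$\ogr$ implies that every automorphism of $\Q$ is inner on $\D[E]$, for every partition $E$.
\end{proposition}
\begin{proof}
Fix an automorphism $\Phi$. Let $H_n=\ell_2(E_n)$ and $\D=\D[E]$. Let $U$ be the unitary group of $\D$, which is a product of compact groups, equipped with its Haar measure. We will show that $\Phi^{-1}$ is inner on $\D$. Since $\Phi$ is arbitrary, this suffices.

For $s\in2^{<\w}$, let $F_s$ be a copy of $H_0\oplus\dots\oplus H_{|s|}$. Identify $\bigoplus_sF_s$ with $H$ by some unitary, and let $\mathcal F=\prod_s\B(F_s)$. For each $b\in2^\w$ define an amplification $\sigma_b:\D\to\mathcal F$, by letting $\sigma_b(a)$ act as $a_0\oplus\dots\oplus a_{|s|}$ on $F_s$ when $s\subset b$, and as $0$ on all other $F_s$.

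Let $X=2^\w\times U$. Throughout, $x$ denotes $(b,u)$ and $x'$ denotes $(b',u')$. Choose a projection $p_b$ lifting $\Phi(\pi\sigma_b(1))$, and a contraction $h_x=p_bh_xp_b$ lifting $\Phi(\pi\sigma_b(u))$. The unit ball $\B_1$ of $\B(H)$ is Polish in the strong$^*$ topology. We topologize $X$ by identifying $x$ with
$$(b,u,p_b,h_x)\,\in\,2^\w\times U\times\B_1\times\B_1.$$

Fix $\varepsilon>0$. Say that $x$ and $x'$ are \emph{$\varepsilon$-matched} if $b\neq b'$ and $\|u_n-u'_n\|<\varepsilon$ for all $n\leq\Delta(b,b')$, where $\Delta(b,b')$ is the length of the longest common initial segment of $b$ and $b'$. In that case the operator
$$d(x,x')\,=\,\sigma_{b'}(1)\sigma_b(u)-\sigma_{b'}(u')\sigma_b(1)$$
has norm less than $\varepsilon$. Join $x$ and $x'$ by an edge of $G_\varepsilon$ if they are $\varepsilon$-matched and
$$\|p_{b'}h_x-h_{x'}p_b\|>2\varepsilon\quad\text{or}\quad\|p_bh_{x'}-h_xp_{b'}\|>2\varepsilon.$$
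This graph is open, because multiplication is strongly continuous on $\B_1$ and the norm is lower semicontinuous.

\medskip
\noindent\emph{Step 1: $G_\varepsilon$ is countably chromatic.}
By $\ogr$, it is enough to color a given $Y\sub X$ with $|Y|<\bb$. Let $\tau$ be an amplification of $\mathcal F$. Lemma~\ref{lem:small}, applied to $\mathcal F$, gives an isometry $v$ such that the operators
\begin{align*}
K_x&=\tau(\sigma_b(u))v-vh_x,\\
K'_x&=\tau(\sigma_b(u))^*v-vh_x^*,\\
L_x&=\tau(\sigma_b(1))v-vp_b
\end{align*}
are compact for all $x\in Y$. Refine the topology of $Y$ to make these three maps norm continuous. The new topology is still separable and metrizable, since the compact operators form a separable space. For $x,x'\in Y$,
\begin{align*}
v^*\tau(d(x,x'))v&=(vp_{b'}+L_{x'})^*(vh_x+K_x)-(vh_{x'}^*+K'_{x'})^*(vp_b+L_x)\\
&=p_{b'}h_x-h_{x'}p_b+R(x,x'),
\end{align*}
where $R(x,x')$ is a sum of six products, each with a compact factor.

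The product, in either order, of a bounded strong$^*$ convergent sequence with a norm convergent sequence of compact operators converges in norm. So $R$ is norm continuous on $Y^2$. Moreover $R(x,x)=0$, because $d(x,x)=0$ and $p_bh_x=h_xp_b$. Thus every point of $Y$ has a neighborhood $O$ such that $\|R\|<\varepsilon$ on $O^2$. The displayed equation shows that $O$ is $G_\varepsilon$-independent, and countably many such neighborhoods cover $Y$.

\medskip
For each $m\geq1$, write $X=\bigcup_lX_{m,l}$, with each $X_{m,l}$ independent in $G_{1/m}$. From now on $X$ has its original topology.

\medskip
\noindent\emph{Step 2: There is a $b\in2^\w$ such that the following holds for almost every $u\in U$. Whenever $(b,u)\in X_{m,l}$, every neighborhood of $(b,u)$ contains a point of $X_{m,l}$ that is $\frac1m$-matched with $(b,u)$.}

Fix $m$, $l$, and a member $O$ of a countable base for $X$. Let $B$ be the set of points in $X_{m,l}\cap O$ that are not $\frac1m$-matched with any point of $X_{m,l}\cap O$. Let $C_b$ be the closure in $U$ of $\{u:(b,u)\in B\}$. If $b\neq b'$, $u\in C_b$, and $u'\in C_{b'}$, then $\|u_n-u'_n\|\geq\frac1m$ for some $n\leq\Delta(b,b')$. So the closed sets $C_b$ are pairwise disjoint, and all but countably many of them are null. Any $b$ for which $C_b$ is null for all choices of $m$, $l$, and $O$ is as required.

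\medskip
Fix such a $b$. Apply Lemma~\ref{lem:W} to $\Phi$ and $\sigma_b$; thresholds and the isometries $W_\varphi$ now refer to this application.

\medskip
\noindent\emph{Step 3: There is a $\varphi\in\w^\w$ such that $h_{(b,u)}W_\varphi\approx W_\varphi u$ for almost every $u\in U$.}

Let $S_{m,l}$ be the set of pairs $(u,h)\in U\times\B_1$ such that every neighborhood of $(b,u,p_b,h)$ contains a point of $X_{m,l}$ that is $\frac1m$-matched with $(b,u)$. For a fixed $x'$, being matched with $x'$ and lying within a given distance of $x'$ are open conditions. So $S_{m,l}$ is a $G_\delta$ set, however complicated $X_{m,l}$ may be. We claim that
\begin{equation}\label{eq:narrow}
\text{if }x=(b,u)\in X_{m,l}\text{ and }(u,h)\in S_{m,l},\text{ then }\|h_x-h\|\leq\tfrac2m.
\end{equation}
Indeed, take points $x'\in X_{m,l}$ that are $\frac1m$-matched with $x$ and converge to $(b,u,p_b,h)$. By independence, $\|p_{b'}h_x-h_{x'}p_b\|\leq\frac2m$. In the limit we get $\|h_x-hp_b\|\leq\frac2m$. Also $h=hp_b$, because $h_{x'}=h_{x'}p_{b'}$. This proves \eqref{eq:narrow}.

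Consider the Borel set of triples $(u,h,\psi)$ such that $(u,h)\in S_{m,l}$ and $\psi$ is a threshold for $(u,h)$. Let $A_{m,l}\sub U$ be its projection. By the Jankov--von Neumann theorem \cite[Theorem 18.1]{Kechris}, this set has a Haar measurable uniformization $u\mapsto(h_{m,l}(u),\psi_{m,l}(u))$ defined on $A_{m,l}$. By the Borel--Cantelli lemma, each $\psi_{m,l}$ is almost everywhere $\leq^*$ a fixed function. So there is one $\varphi$ such that, for all $m$ and $l$, we have $\psi_{m,l}(u)\leq^*\varphi$ for almost every $u\in A_{m,l}$.

Suppose $u$ avoids these countably many null sets and the null set from Step 2. Let $x=(b,u)$. Given $m$, choose $l$ with $x\in X_{m,l}$. By Step 2, $(u,h_x)\in S_{m,l}$. This pair has a threshold, so $u\in A_{m,l}$. Hence $h_{m,l}(u)W_\varphi\approx W_\varphi u$, and \eqref{eq:narrow} gives $\|h_xW_\varphi-W_\varphi u\|_e\leq\frac2m$. Since $m$ was arbitrary, Step 3 is proved.

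\medskip
To finish, note that the set of $a\in\D$ satisfying
$$\Phi(\pi\sigma_b(a))\,\pi(W_\varphi)\,=\,\pi(W_\varphi)\,\pi(a)$$
is a subalgebra, and that it contains a conull subset of $U$. Every member of $U$ is a product of two members of any conull set, and $U$ spans $\D$. So the equation holds for all $a\in\D$. Applying $\Phi^{-1}$ to it, we see that $\Phi^{-1}$ satisfies the hypothesis of Lemma~\ref{lem:all}, with $v$ any lift of $\Phi^{-1}(\pi(W_\varphi))$.
\end{proof}

It remains to glue the implementing unitaries together. This part follows \cite{Farah}, with reflection in place of $\oca$. We use two classical results. Kadison and Ringrose \cite{KR} proved that an automorphism $\Psi$ of a $\mathrm C^*$-algebra with $\|\Psi-\mathrm{id}\|<2$ is the exponential of a $*$-derivation. Sakai \cite{Sakai} proved that every derivation of a simple unital $\mathrm C^*$-algebra is inner. Consequently, every automorphism of $\Q$ at distance less than $2$ from an inner automorphism is inner.

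\begin{proof}[Proof of Theorem~\ref{thm:inner}]
Let $\Phi$ be an automorphism of $\Q$. By Proposition~\ref{prop:local}, after composing with an inner automorphism we may assume that $\Phi$ fixes the image of every diagonal operator. The same proposition then shows that, on each block-diagonal algebra, $\Phi$ is implemented by a member of $\TT^\w$.

Given a partition $E$, let $z$ and $z'$ implement $\Phi$ on $\D^0[E]$ and $\D^1[E]$, respectively. Both implement it on $\D[E]$, so $\diam(\bar zz')[E_n]\to0$. Multiply $z$ by a constant on each $E_{2n}\cup E_{2n+1}$, choosing the constants recursively so that $\bar zz'$ has the same value at the last point of $E_{2n+1}$ and the first point of $E_{2n+2}$. By Lemma~\ref{lem:basic}(2), the resulting unitary $z^E$ implements $\Phi$ on both algebras, and hence on $\T[E]$. By the same lemma,
$$\osc_E(\bar z^Ez^F)=0\quad\text{whenever }E\leq^*F.$$

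Topologize the set of partitions by identifying $E$ with $(E,z^E)\in2^\w\times\TT^\w$. Join $E$ and $E'$ if there are $i$ and $j$, both $E$-close and $E'$-close, such that the values of $\bar z^Ez^{E'}$ at $i$ and $j$ differ by more than $\frac14$. This is an open graph.

Let $Y$ be a set of fewer than $\bb$ partitions, and let $F$ be an upper bound for $Y$. For each $E\in Y$, choose $k$ such that $\bar z^Ez^F$ varies by at most $\frac18$ on every $E$-close pair $\{i,j\}$ with $\max\{i,j\}\geq k$. Color $E$ by $k$, together with the cell containing $z^E\rest k$ in a fixed finite partition of $\TT^k$ into sets of diameter at most $\frac18$ in the maximum metric. Two partitions of the same color are not joined, as one sees by considering the cases $\max\{i,j\}<k$ and $\max\{i,j\}\geq k$. By $\ogr$, the whole graph is countably chromatic.

The order $\leq^*$ is $\sigma$-directed, so some independent set $Z$ is cofinal. Then there is a $k$ for which $\{f_E(k):E\in Z\}$ is unbounded. For each $m$, choose $E^m\in Z$ such that any two points of $[k,m]$ are $E^m$-close. Let $z\in\TT^\w$ be a cluster point of the sequence $z^{E^m}$. If $E\in Z$ and $i,j\geq k$ are $E$-close, then they are also $E^m$-close for all large $m$. By independence, the values of $\bar zz^E$ at $i$ and $j$ differ by at most $\frac14$. Thus $\osc_E(\bar zz^E)\leq\frac14$ for every $E\in Z$.

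Every $a\in\Q$ belongs to $\pi(\T[E])$ for some $E\in Z$. By Lemma~\ref{lem:basic}(3),
$$\|\Phi(a)-\Ad\pi(z)(a)\|\,=\,\|\Ad\pi(\bar zz^E)(a)-a\|\,\leq\,\tfrac32\|a\|.$$
So $\Phi$ is within distance $\frac32$ of an inner automorphism, and is therefore inner.
\end{proof}

%%%%%%%%%%%%
\section{Automorphisms in the Laver and Mathias models}
%%%%%%%%%%%%

By a \emph{Laver--Mathias iteration} we mean a countable support iteration in which every iterand is Laver forcing or Mathias forcing. This section is devoted to the following theorem.

\begin{theorem}\label{thm:models}
Assume $\ch$. Every Laver--Mathias iteration of length $\w_2$ forces $\ogr$, and hence forces that every automorphism of $\Q$ is inner.
\end{theorem}

It helps to code open graphs by sets of integers. Given an open graph on $X$, fix a base $\{O_m:m\in\w\}$ of nonempty sets. Let $K$ be the set of pairs $(m,m')$ such that every point of $O_m$ is joined to every point of $O_{m'}$. Replace each point by the set of $m$ for which $O_m$ contains it, obtaining a family $\X\sub\mathcal P(\w)$.

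Call $I\sub\w$ \emph{free} if $I^2\cap K=\emptyset$. A subfamily of $\X$ is independent exactly when its union is free. So it is countably chromatic exactly when it is \emph{covered}, meaning that there are countably many free sets such that each member of the subfamily is contained in one of them. Say that $x\sub\w$ \emph{escapes} a model $N$ if it is contained in no free set belonging to $N$.

In a Laver or Mathias poset, an extension is \emph{pure} if it has the same stem. We use two standard facts about these posets (see \cite{BJ}). Every statement of the forcing language is decided by a pure extension of any given condition. Also, for every name for an ordinal, every condition has a pure extension forcing the name into a countable set of the ground model. Below, $\theta$ is a sufficiently large regular cardinal.

\begin{lemma}\label{lem:onestep}
Let $\PP$ be Laver or Mathias forcing, let $N\prec H(\theta)$ be countable with $K\in N$, and suppose $x$ escapes $N$. Every $p\in\PP\cap N$ has an $(N,\PP)$-generic extension forcing that $x$ escapes $N[\dot G]$.
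\end{lemma}
\begin{proof}
For each name $\dot I\in N$ for a free set, consider the set
$$\{r\in\PP\cap N:r\forces m\notin\dot I\text{ for some }m\in x\}.$$
Every $r\in\PP\cap N$ has a pure extension in this set. To see this, choose in $N$ a decreasing sequence of pure extensions $r_m$ of $r$, with $r_m$ deciding whether $m\in\dot I$. The set $I=\{m:r_m\forces m\in\dot I\}$ is free and belongs to $N$. So there is an $m\in x\setminus I$, and $r_m$ is as required.

Likewise, for each name $\dot\xi\in N$ for an ordinal, every $r\in\PP\cap N$ has a pure extension in the set of conditions in $\PP\cap N$ that force $\dot\xi\in N$. List the sets of these two kinds as $\langle D_j:j\in\w\rangle$. It suffices to find $q\leq p$ below which every $D_j$ is predense.

For Laver forcing, let $s$ be the stem of $p$. At stage $j$, consider each node $t$ of length $|s|+j$ in the current tree, and replace the subtree through $t$ by a pure extension belonging to $D_j$. This is possible because, inductively, that subtree belongs to $N$. Nodes of length at most $|s|+j+1$ are not changed after stage $j$. So the intersection of these trees is a Laver tree $q$, and it has the required property.

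For Mathias forcing, let $p=(s,A)$. Choose infinite sets $A\supseteq A_0\supseteq A_1\supseteq\cdots$ in $N$, with $n_j=\min A_j\notin A_{j+1}$, such that $(s\cup t,A_j)$ extends a member of $D_i$ for all $i\leq j$ and all $t\sub\{n_0,\dots,n_{j-1}\}$. Each step requires only finitely many pure extensions. Then $q=(s,\{n_j:j\in\w\})$ works.
\end{proof}

The next lemma is a preservation argument of the kind found in \cite[Chapter 6]{BJ}.

\begin{lemma}\label{lem:iteration}
If a family $\X$ is not covered, then it is not covered after forcing with any Laver--Mathias iteration.
\end{lemma}
\begin{proof}
Let $\PP_\lambda$ be the iteration, and let $N\prec H(\theta)$ be countable with $K,\PP_\lambda\in N$. Since $\X$ is not covered, some $x\in\X$ escapes $N$. Say that $q\in\PP_\alpha$ is \emph{good} if it is $(N,\PP_\alpha)$-generic and forces that $x$ escapes $N[\dot G_\alpha]$. We prove the following by induction on $\beta\in N\cap(\lambda+1)$.
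\begin{itemize}
\item[$(\dagger)$] Suppose $\alpha\in N\cap\beta$, that $q\in\PP_\alpha$ is good, and that $q$ forces $\dot p\in\PP_\beta\cap N$ and $\dot p\rest\alpha\in\dot G_\alpha$. Then there is a good $r\in\PP_\beta$ with $r\rest\alpha=q$ that forces $\dot p\in\dot G_\beta$.
\end{itemize}
Without the clause about $x$, this is the usual extension lemma for proper iterations (see \cite{Abraham}). The step from $\gamma$ to $\gamma+1$ follows from the induction hypothesis and Lemma~\ref{lem:onestep}, applied to $N[G_\gamma]$ in $V[G_\gamma]$.

Suppose $\beta$ is a limit. Fix $\alpha=\alpha_0<\alpha_1<\cdots$ cofinal in $N\cap\beta$, with each $\alpha_n\in N$. List the dense open subsets of $\PP_\beta$ in $N$ as $D_n$, and the $\PP_\beta$-names for free sets in $N$ as $\dot I_n$. Starting from $q_0=q$ and $\dot p_0=\dot p$, we build good conditions $q_n\in\PP_{\alpha_n}$ and names $\dot p_n$ such that $q_n$ forces $\dot p_n\in\PP_\beta\cap N$ and $\dot p_n\rest\alpha_n\in\dot G_{\alpha_n}$.

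Given $q_n$ and $\dot p_n$, work in $V[G_{\alpha_n}]$ with $q_n\in G_{\alpha_n}$. Let $I$ be the set of $m$ such that no $p'\leq p_n$ with $p'\rest\alpha_n\in G_{\alpha_n}$ forces $m\notin\dot I_n$. Then $I\in N[G_{\alpha_n}]$. Any two members of $I$ are forced into $\dot I_n$ by a single condition, so $I$ is free. Hence there is an $m\in x\setminus I$. It follows that some $p_{n+1}\leq p_n$ in $D_n$, with $p_{n+1}\rest\alpha_n\in G_{\alpha_n}$, forces $m\notin\dot I_n$. By elementarity we can find $p_{n+1}$ in $N[G_{\alpha_n}]\cap V=N$.

The induction hypothesis now gives a good $q_{n+1}\in\PP_{\alpha_{n+1}}$ with $q_{n+1}\rest\alpha_n=q_n$ that forces $\dot p_{n+1}\rest\alpha_{n+1}\in\dot G_{\alpha_{n+1}}$. As in the usual proof, $r=\bigcup_nq_n$ forces every $\dot p_n$ into $\dot G_\beta$. So $r$ is $(N,\PP_\beta)$-generic, and it forces $x\not\sub\dot I_n$ for all $n$. This proves $(\dagger)$.

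Finally, given a condition $p$ and a name for a countable sequence of free sets, choose $N$ containing both. By $(\dagger)$ with $\alpha=0$ and $\beta=\lambda$, an extension of $p$ forces that none of these free sets contains $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:models}]
Let $G$ be generic for the iteration. In $V[G]$ we have $\bb=\aleph_2$. Suppose that $K$ and $\X$ code an open graph in $V[G]$, and that $\X$ is not covered.

The iteration has the $\aleph_2$-chain condition, each $V[G_\alpha]$ with $\alpha<\w_2$ satisfies $\ch$, and no new reals appear at stages of uncountable cofinality. Closing off in the usual way, we find an $\alpha<\w_2$ of cofinality $\w_1$ such that
\begin{itemize}
\item[$\circ$] $K$ and $\X_\alpha=\X\cap V[G_\alpha]$ belong to $V[G_\alpha]$, and
\item[$\circ$] for every countable sequence of free sets in $V[G_\alpha]$, some member of $\X_\alpha$ is contained in none of them.
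\end{itemize}
Thus $\X_\alpha$ is not covered in $V[G_\alpha]$. The model $V[G]$ is an extension of $V[G_\alpha]$ by a Laver--Mathias iteration. By Lemma~\ref{lem:iteration}, $\X_\alpha$ is not covered in $V[G]$ either. Since $|\X_\alpha|\leq\aleph_1<\bb$, this proves $\ogr$. The last assertion follows from Theorem~\ref{thm:inner}.
\end{proof}

\begin{corollary}
In the Laver model and in the Mathias model, every automorphism of the Calkin algebra is inner, while $\pwmf$ has a nontrivial automorphism. In particular, $\ogr$ does not imply $\oca$.
\end{corollary}
\begin{proof}
Nontrivial automorphisms of $\pwmf$ exist in these models by \cite{SS} or \cite{BD}. By \cite{DFV}, they do not exist under $\oca$.
\end{proof}

The same reflection works for finite support iterations, where the preservation step is already known. Chodounsk\'y and Zapletal proved in \cite{CZ} that a finite support iteration of $\sigma$-centered posets is Y-c.c., and that a Y-c.c.\ poset cannot make an open graph of the ground model countably chromatic unless it already was.

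\begin{proposition}
Let $\kappa$ be an uncountable regular cardinal with $\lambda^{\aleph_0}<\kappa$ for all $\lambda<\kappa$. The finite support iteration of Hechler forcing of length $\kappa$ forces $\mathfrak c=\kappa$ and $\ogr$. Hence it forces that every automorphism of $\Q$ is inner.
\end{proposition}
\begin{proof}
The extension satisfies $\bb=\mathfrak c=\kappa$, and each intermediate model has fewer than $\kappa$ reals. Repeat the proof of Theorem~\ref{thm:models} with an $\alpha<\kappa$ of uncountable cofinality, using \cite{CZ} in place of Lemma~\ref{lem:iteration}.
\end{proof}

In the Miller model $\bb=\aleph_1<\dd$, so $\ogr$ fails and there is also no bowtie of unitaries. Neither of our methods decides the following.

\begin{question}
Does the Calkin algebra have an outer automorphism in the Miller model?
\end{question}

\end{document}
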